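\documentclass[12pt, a4paper, reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
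\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Average rank in congruence families]{Average rank at most $\frac12+\varepsilon$ in congruence families of genus $g$ hyperelliptic curves with a Weierstrass point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11G30, 11G05, 11G10}

\begin{document}

\begin{abstract}
Order the genus $g\geq 1$ hyperelliptic curves over $\bQ$ with a rational Weierstrass point by naive height, and let $\varepsilon>0$.
We prove that every family defined by congruence conditions contains a subfamily of the same kind, hence of positive density, in which the Jacobians have average Mordell--Weil rank at most $\frac12+\varepsilon$.
In this subfamily the $2^\infty$-Selmer groups follow the distribution of Bhargava--Kane--Lenstra--Poonen--Rains up to an error $\varepsilon$.
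The results are unconditional and include elliptic curves.
They follow from a Selmer version of Goldfeld's conjecture in which the twists stay bounded while the height of the curve tends to infinity.
\end{abstract}

\maketitle

\section{Introduction}

The minimalist conjecture predicts average rank $\frac12$ for elliptic curves, and for hyperelliptic Jacobians with a Weierstrass point, ordered by height.
Under the generalized Riemann hypothesis, Young \cite{You} bounded the average analytic rank of elliptic curves over $\bQ$ by $\frac{25}{14}$.
In genus $g$ over a number field $K$, Jeong--Park \cite{JP} obtained the bound $\frac12+\frac32g(2g+1)[K:\bQ]$, assuming the Hasse--Weil conjecture as well.
Unconditional bounds concern the Mordell--Weil rank.
Bhargava--Gross \cite{BG13} proved the bound $\frac32$ in every genus and every congruence family, and Bhargava--Shankar--Wang \cite{BSW26} extended it to global fields.
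More is known in genus two \cite{RT} and in genus one, where Bhargava--Shankar \cite{BS} obtained $0.885$, and $\frac34$ in large families with equidistributed root numbers.
The value $\frac12$ was reached by Smith \cite{Smi} for the quadratic twists of one fixed curve, but such a family has density zero.

Here we come arbitrarily close to $\frac12$ in families of positive density.
Put $n=2g+1$, and let $\cH$ be the set of curves
\begin{align*}
    C: y^2=f(x)=x^{n}+a_2x^{n-2}+\cdots+a_n, \qquad a_i\in\bZ,\quad \Delta(f)\neq0,
\end{align*}
such that no prime $p$ satisfies $p^{2i}\mid a_i$ for all $i$.
The height is $H(C)=\max|a_i|^{1/2i}$, as in \cite{JP}.
For $\cF\subset\cH$, let $\cF(X)$ be the set of its members of height at most $X$. Densities are taken with respect to $\cH(X)$.
A \emph{congruence family} is a nonempty subset of $\cH$ defined by a condition on $(a_2,\ldots,a_n)$ modulo some integer $m$. It has positive density.
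Let $\tw(C)$ be the largest integer $d$ with $d^i\mid a_i$ for all $i$, and put
\begin{align*}
    \cF_D:=\{C\in\cF:\tw(C)\geq D\}.
\end{align*}
We write $J$ for the Jacobian of $C$ and $J^d$ for its quadratic twist by $d$.
Let $\mu$ be the distribution conjectured for $2^\infty$-Selmer groups in \cite{BKLPR} (cf.\ section \ref{subsec: model}).
It gives mass $\frac12$ to each of the coranks $0$ and $1$.
Distances between distributions are measured in total variation.

\begin{theorem} \label{mainthm: rank}
Let $g\geq1$, let $\cF$ be a congruence family, and let $\varepsilon>0$.
There is a congruence family $\cF'\subset\cF$ such that, for all large $X$:
\begin{enumerate}
    \item the distribution of $\Sel_{2^\infty}(J)$ over $\cF'(X)$ is within $\varepsilon$ of $\mu$;
    \item the average corank of $\Sel_{2^\infty}(J)$ over $\cF'(X)$ is within $\varepsilon$ of $\frac12$.
\end{enumerate}
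In particular,
\begin{align*}
    \limsup_{X\to\infty}\frac{1}{\#\cF'(X)}\sum_{C\in\cF'(X)}\rank J(\bQ)\leq\frac12+\varepsilon.
\end{align*}
The same statements hold for the positive density family $\cF_D$, for every sufficiently large $D$.
\end{theorem}

Thus a proportion at least $\frac12-\varepsilon$ of these Jacobians have rank $0$, and at least $1-\varepsilon$ have rank at most $1$.
When $g=1$, the family $\cH_D$ consists of the curves $y^2=x^3+Ax+B$ with $d^2\mid A$ and $d^3\mid B$ for some $d\geq D$.
If one grants the $2$-converse theorem of the preprint \cite{OAI}, then analytic ranks $0$ and $1$ each occur with proportion at least $\frac12-\varepsilon$ in this family.
We make no use of that preprint.

Theorem \ref{mainthm: rank} does not settle the conjecture for $\cH$ itself, since the density of $\cF'$ tends to $0$ with $\varepsilon$.
We deduce it from the following result.

\begin{theorem} \label{mainthm: twist}
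Let $g\geq1$ and $\varepsilon>0$, and let $a\bmod m$ be a residue class containing a squarefree integer.
For every sufficiently large $D$, all $C\in\cH$ outside a set of upper density at most $\varepsilon$ have the following property.
The distribution of $\Sel_{2^\infty}(J^d)$, as $d$ runs over the squarefree integers $d\equiv a\pmod m$ in $[1,D]$, is within $\varepsilon$ of $\mu$.
\end{theorem}

The closest earlier result is that of Smith \cite{Smi}, where $C$ is fixed and $D\to\infty$.
In Theorem \ref{mainthm: twist} the limits are exchanged, and this is what produces families of positive density.
Smith's method needs the primes dividing $d$ to equidistribute in number fields attached to $C$.
In our setting these primes are bounded, while the discriminants of the fields tend to infinity.
Averaging over $C$ by the geometry of numbers recovers some equidistribution, but only for classes with coefficients in $J[2]$.

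\smallskip

Our main point is that this is enough: randomness modulo $2$ forces randomness modulo every $2^k$.
We describe $\Sel_{2^k}(J^d)$ by a $2$-adic matrix whose reduction modulo $2$ is a random alternating matrix.
About its higher digits we know only that they depend polynomially on the twist.
Proposition \ref{prop: lift} shows that the Schur complements of any such matrix equidistribute, whatever the higher digits are.
It has two ingredients.
A Ramsey argument modulo $4$ shows that a certain bilinear form has large rank, and a Gowers norm estimate passes from this form to all powers of $2$.

Several tools are borrowed.
The orbit count in section \ref{subsec: count} adapts \cite{BG13} to nonsplit orthogonal groups.
The decomposition of the twists into boxes, and the principle that $J^d[2^k]$ varies polynomially along them, come from \cite{Smi}.
The Markov chain in Lemma \ref{lem: mixing} refines that of Klagsbrun--Mazur--Rubin \cite{KMR14}.
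Twisting by primes with no local $2$-torsion goes back to Mazur--Rubin \cite{MR}, and Lemma \ref{lem: gowers} is in the spirit of the nonclassical polynomials of Tao--Ziegler \cite{TZ}.

Section \ref{sec: setup} collects the local facts and recalls $\mu$.
All averaging over curves is done in section \ref{sec: counting}.
Section \ref{sec: lift} contains the result on matrices and uses no number theory.
Both theorems are proved in section \ref{sec: AR}.

\section{Setup and local conditions} \label{sec: setup}

\subsection{Local conditions}

Let $\chi_d$ be the character of $\bQ(\sqrt d)$.
We identify $J^d[2^\infty]$ with $J[2^\infty]$, the Galois action being multiplied by $\chi_d$.
For a power $N$ of $2$, a class in $H^1(\bQ_v,J^d[N])$ is \emph{Kummer} if it vanishes in $H^1(\bQ_v,J^d)$.
This notion is compatible with the inclusions of torsion subgroups.
At an odd prime, it is equivalent to vanishing in $H^1(\bQ_v,J^d[2^\infty])$.
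Put $V_v:=H^1(\bQ_v,J[2])$, let $L_v^d\subset V_v$ be the Kummer subgroup for $J^d$, and put $L_v:=L_v^1$.
For a finite set $S$ of places, let $V_S:=\bigoplus_{v\in S}V_v$.
We have $\#L_v=|2|_v^{-g}\#J[2](\bQ_v)$, so
\begin{align} \label{eqn: size}
    (\#V_S)^{1/2}=\prod_{v\in S}\#J[2](\bQ_v)\qquad\text{if } 2,\infty\in S.
\end{align}

We recall the following from \cite[\S4]{PR}, \cite[\S5]{Yu} and \cite[\S3]{KMR13}.
A Lagrangian is a subspace of half dimension on which the quadratic form vanishes.

\begin{theorem} \label{thm: PR}
There are quadratic forms $\fq_v:V_v\to\bF_2$, polarizing to the Tate pairings, for which every $L_v^d$ is Lagrangian. Moreover:
\begin{enumerate}
    \item Choose Lagrangians at the places outside $S$, almost all unramified. The global classes satisfying these conditions have Lagrangian image in $V_S$.
    \item If two Selmer groups are defined by Lagrangians $(L'_v)$ and $(L''_v)$, then their dimensions differ by $\sum_v\dim L_v'/(L_v'\cap L_v'')$ modulo $2$.
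\end{enumerate}
\end{theorem}

For each odd prime $p$, fix a Frobenius element $F_p$ and a lift $\tau_p$ of a generator of tame inertia, in the same decomposition group.

\begin{lemma} \label{lem: local}
Let $p$ be odd and let $d$ be squarefree.
\begin{enumerate}
    \item If $p\nmid d$ and $p^2\nmid\Delta(f)$, the Kummer classes in $H^1(\bQ_p,J^d[N])$ are the unramified ones.
    \item If $p\mid d$ and $p\nmid\Delta(f)$, then $L_p^d\cap L_p=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), the naive model is regular with geometrically integral special fiber (cf.\ \cite[\S2.1]{JP}).
So the N\'eron model has connected special fiber, $J^d(\bQ_p^{\mathrm{ur}})$ is $2$-divisible, and Kummer classes are unramified.
Both groups have order $\#J^d[N](\bQ_p)$.
In (2), a Kummer cocycle has the form $w(\sigma)=(\chi_d(\sigma)\sigma-1)P$ with $P\in J[2^\infty]$, and $w(\tau_p)=-2P$.
If this vanishes, then $w$ is a coboundary in $J[2]$.
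\end{proof}

If $p\nmid2\Delta(f)$, then $\dim L_p$ is one less than the number of irreducible factors of $f$ modulo $p$.

\begin{definition}
A prime $p\nmid 2\Delta(f)$ is \emph{silent}, \emph{mixing}, or \emph{active} if the factors of $f$ modulo $p$ have degrees $(n)$, $(1,n-1)$, or $(1,1,n-2)$, respectively.
\end{definition}

At a silent prime, $V_p=0$.
At a mixing prime, $V_p$ is a hyperbolic plane. Its two Lagrangians are $L_p$ and the line $L_p^d$ for $p\mid d$.
Put $\Omega:=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, and define $\xi_p(d)\in\{0,1\}$ by $\chi_d(F_p)=(-1)^{\xi_p(d)}$.

\begin{lemma} \label{lem: active}
Let $p$ be active.
There are a matrix $\Phi_p\equiv\Omega\pmod 2$ over $\bZ_2$ and linear functions $y_p,z_p$ of the pair $(w(\tau_p),w(F_p))\in J[N]^2$, with values in $(\bZ/N)^2$ and independent of $d$, such that:
\begin{enumerate}
    \item a Kummer cocycle for $J^d[N]$ has $y_p=0$ if $p\nmid d$, and $z_p=\xi_p(d)\Phi_py_p$ if $p\mid d$;
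    \item on $J[2]$-valued cocycles, $(y_p,z_p)$ gives coordinates $V_p\cong\bF_2^2\times\bF_2^2$ in which $\fq_p=y_p\cdot z_p$ and $L_p=\{y_p=0\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The element $F_p$ has odd order on $J[2]$.
So the Tate module splits as $T^+\oplus T^-$, where $T^+\cong\bZ_2^2$, $F_p\equiv1\pmod 2$ on $T^+$, and $F_p-1$ is invertible on $T^-$.
Writing $+$ for the projection, put
\begin{align*}
    y_p:=w(\tau_p)^+,\qquad z_p:=\Omega\Bigl(w(F_p)^+-\frac{1-F_p}{2}\,y_p\Bigr),\qquad \Phi_p:=\Omega F_p|_{T^+}.
\end{align*}
If $p\nmid d$, a Kummer cocycle vanishes on inertia.
If $p\mid d$, the formula $w(\sigma)=(\chi_d(\sigma)\sigma-1)P$ gives $w(F_p)^+=\frac12(1-\chi_d(F_p)F_p)y_p$. This proves (1).
Only $T^+$ contributes to $V_p$, so $(y_p,z_p)$ are coordinates on it.
The form $\fq_p$ vanishes on $\{y_p=0\}$, $\{z_p=0\}$ and $\{z_p=\Omega y_p\}$, and $y_p\cdot z_p$ is the only nondegenerate form that does so.
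\end{proof}

\subsection{The random model} \label{subsec: model}

We recall the construction of \cite{BKLPR}.
Give $(\bZ/2^k)^{2e}$ the quadratic form $y\cdot z$.
A Lagrangian is now a free direct summand of rank $e$ on which the form vanishes.
The Lagrangians complementary to $\{y=0\}$ are the graphs of the alternating matrices.
Fix a Lagrangian $Z$.
The Lagrangians $W$ fall into two \emph{components}, according to the parity $\iota\in\{0,1\}$ of $\dim(W/2\cap Z/2)$, and each component has
\begin{align} \label{eqn: component}
    2^{k\binom e2}\prod_{i=1}^{e-1}(1+2^{-i})
\end{align}
elements.
We have $\mu=\frac12(\mu^0+\mu^1)$, where $\mu^\iota$ is a probability distribution on the groups $(\bQ_2/\bZ_2)^\iota\oplus A\oplus A$ with $A$ a finite abelian $2$-group.
The distribution $\mu_k^\iota$ of the $2^k$-torsion of such a group is the limit, as $e\to\infty$, of the distribution of $W\cap Z$ for $W$ uniform in the component $\iota$.

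Two Lagrangians over $\bF_2$ in the same component have a common Lagrangian complement.
Indeed, in a suitable hyperbolic basis they are $\langle u_1,\ldots,u_e\rangle$ and $\langle u_1',\ldots,u'_{2j},u_{2j+1},\ldots,u_e\rangle$.
A complement is spanned by the $u_{2i-1}+u'_{2i}$ and $u_{2i}+u'_{2i-1}$ for $i\leq j$, together with $u'_{2j+1},\ldots,u'_e$.

\section{Countings and boxes} \label{sec: counting}

\subsection{Classes with prescribed localization} \label{subsec: count}

Let $S$ be a finite set of places containing $2$ and $\infty$, and put
\begin{align*}
    R_S:=\{w\in H^1(\bQ,J[2]):w_v\in L_v\text{ for all }v\notin S\}.
\end{align*}
Let $\mathcal X_S$ be the set of $f\in\bR^{2g}\times\prod_{p\in S}\bZ_p^{2g}$ with all components separable.
The spaces $V_S=V_S(f)$ form a finite covering of $\mathcal X_S$.
So it makes sense to say that a subset $\cB(f)\subset V_S(f)$ is locally constant in $f$.

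\begin{proposition} \label{prop: count}
Let $\eta>0$ and $K\geq1$. Let $\cB(f)\subset V_S(f)$ be locally constant with $\#\cB(f)\leq\eta(\#V_S(f))^{1/2}$.
The curves for which at least $K$ nonzero elements of $R_S$ localize into $\cB(f)$ have upper density $O_g(\eta/K)$.
The implied constant does not depend on $S$.
\end{proposition}

\begin{proof}
\emph{Step 1: orbits.}
We recall the parametrization of \cite[\S\S4--8]{BG13} and \cite{BG14}.
Let $f$ be separable over a field $F$ of characteristic $0$, and write $F[\theta]=F[x]/(f)$.
Then $H^1(F,J[2])$ is the kernel of the norm on the square classes of $F[\theta]$.
To a class $w$, attach the space $F[\theta]$ with the form $\mathrm{Tr}(wab/f'(\theta))$ and the operator $\theta$.
This is a bijection onto the isomorphism classes of pairs $(U,T)$, where $U$ is an $n$-dimensional quadratic space of determinant $(-1)^g$ and $T$ is self-adjoint with characteristic polynomial $f$.
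The stabilizer of $T$ in $\SO(U)$ is $J[2]$.
We have $w=0$ exactly when $TU'\perp U'$ for some isotropic subspace $U'$ of dimension $g$.
If $p$ is odd, $f\in\bZ_p[x]$ and $w\in L_p$, then $U$ is split and $T$ preserves a self-dual lattice.

So only finitely many spaces $U$ over $\bQ$ arise from the groups $R_S$.
For such a $U$, let $G=\SO(U)$, and let $\mathbf V$ be the space of self-adjoint operators of trace zero. Its dimension is $\nu:=g(2g+3)$.
The Jacobian of the orbit map is a nonzero constant \cite[\S10]{BG13}. This is a geometric statement, so it holds for every $U$.
Hence we can scale rational invariant volume forms on $G$ and $\mathbf V$ so that, at every place,
\begin{align} \label{eqn: jacobian}
    \int_{\mathbf V(\bQ_v)}\phi\,dT=\int_{\bQ_v^{2g}}\frac{1}{\#J[2](\bQ_v)}\sum_{T}\int_{G(\bQ_v)}\phi(h^{-1}Th)\,dh\,df,
\end{align}
where $T$ runs over the orbits with characteristic polynomial $f$.

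\emph{Step 2: test functions.}
Put $Y=X^2$.
Send $C\in\cH(X)$ to the point of $\mathcal X_S$ with real component $(a_i/Y^i)$ and $p$-adic components $(a_i)$.
After discarding an arbitrarily small proportion of the curves, we may assume that $f$ is irreducible and that this point lies in a fixed compact set $\mathcal C\subset\mathcal X_S$ of volume at most $2^{2g}$.

Using local sections and a partition of unity, choose for each $U$ a continuous function $\phi_S\geq0$ of compact support on $\prod_{v\in S}\mathbf V(\bQ_v)$.
We require its orbital integral to be $1$ on the orbits with $f\in\mathcal C$ and class in $\cB(f)$.
On the orbits with class in $\cB(f)$ over a small neighborhood of $\mathcal C$ we require it to be at most $1$, and elsewhere $0$.
Each element of $V_S(f)$ belongs to at most one $U$.
So \eqref{eqn: size} and \eqref{eqn: jacobian} give $\sum_U\int\phi_S\ll_g\eta$.

For $p\notin S$, let $\phi_p$ be the indicator function of $\mathbf V(\bZ_p)$ divided by the volume of $G(\bZ_p)$, both taken for a self-dual lattice.
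The number $\int\phi_p$ does not depend on $U$, and it equals $\prod_{i\leq g}(1-p^{-2i})^{-1}$ for almost all $p$.
Thus $\phi:=\phi_S\prod_{p\notin S}\phi_p$ satisfies $\sum_U\int_{\mathbf V(\bA)}\phi\ll_g\eta$.

Let $\phi_Y$ be $\phi$ with its real variable divided by $Y$.
Let $\mathbf V^*$ be the set of $T\in\mathbf V(\bQ)$ with irreducible characteristic polynomial and nonzero class. Their stabilizers in $G(\bQ)$ are trivial.
By unfolding, the number of remaining pairs $(C,w)$ with $0\neq w\in R_S$ localizing into $\cB(f)$ is at most
\begin{align*}
    Y^\nu\sum_U\int_{G(\bQ)\backslash G(\bA)}I_Y(h)\,dh,\qquad I_Y(h):=Y^{-\nu}\sum_{T\in\mathbf V^*}\phi_Y(h^{-1}Th).
\end{align*}
For fixed $h$, comparison with a Riemann sum gives $\limsup_YI_Y(h)\leq\int\phi$.
The Tamagawa number of $G$ is $2$, and $\#\cH(X)\asymp Y^\nu$.
By Fatou's lemma, it suffices to bound $I_Y$ by an integrable function independent of $Y$.
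Constants may now depend on $U$ and $\phi$.

\emph{Step 3: the cusp.}
Let $\rho\leq g$ be the Witt index of $U$.
Take a basis $e_1,\ldots,e_n$ in which the $(e_i,e_{n+1-i})$, $i\leq\rho$, are orthogonal hyperbolic pairs and the other vectors span their orthogonal complement.
By reduction theory, we may take $h$ in a Siegel set.
Then $t^{-1}h$ lies in a fixed compact set, for a positive real matrix $t=\diag(t_1,\ldots,t_n)$ with
\begin{align*}
    t_it_{n+1-i}=1,\qquad t_i=1\ \ (\rho<i\leq n-\rho),\qquad s_j:=t_j/t_{j+1}\gg1.
\end{align*}
The Haar measure contributes $\delta(t)\,d^\times t$, where $\delta(t)=\prod_{i<j,\ i+j\leq n}(t_it_j)^{-1}$.
An operator contributing to $I_Y(h)$ lies in a fixed lattice and satisfies $\langle Te_i,e_j\rangle\ll Y/(t_it_j)$.

Suppose that such an operator exists.
If $s_i/Y=t_it_{n-i}/Y$ were large for some $i\leq\rho$, then $T$ would preserve $\langle e_1,\ldots,e_i\rangle$.
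If $\rho=g$ and $t_g^2/Y$ were large, then the class of $T$ would be zero.
Hence $s_j=s_{n-j}\ll Y$ for all $j$, and $s_g=t_g\ll Y^{1/2}$.
Counting lattice points and using $t_it_j=s_js_{j+1}\cdots s_{n-i}$, we obtain
\begin{align*}
    \delta(t)I_Y(h)\ll\delta(t)\prod_{i\leq j,\ i+j\leq n}\max\Bigl(1,\frac{t_it_j}{Y}\Bigr)=\prod_{i=1}^g\prod_{j=i}^{n-i}\frac{s_j}{\min(t_it_j,Y)}.
\end{align*}
Every factor is $O(1)$.
The factor with $(i,j)=(1,g)$ is $\ll\max(t_1^{-1},Y^{-1/2})\ll t_1^{-1/2g}$, because $t_1\ll Y^g$.
Since $t_1=s_1\cdots s_\rho$, this bound is integrable.
\end{proof}

\subsection{Boxes}

Fix integers $M\geq n$ and $r,s\geq1$.
Put $\cL:=\log D$ and $x_0:=\exp(\sqrt{\cL})$.
In this subsection, $o(1)$ refers to $D\to\infty$.

\begin{definition}
A \emph{box} for $f$ is a set of squarefree integers in $[1,D]$ of the form
\begin{align*}
    \{d_0\,p_1\cdots p_r\,q_1\cdots q_r\,\ell_1\cdots\ell_s: p_i\in P_i,\ q_i\in Q_i,\ \ell_j\in\mathcal M_j\}.
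\end{align*}
Here the \emph{pools} $P_i,Q_i,\mathcal M_j$ are disjoint sets of primes not dividing $d_0$, such that:
\begin{enumerate}
    \item the primes in $P_i$ are active, those in $Q_i$ are silent, and those in $\mathcal M_j$ are mixing;
    \item the primes in one pool are congruent modulo $8\cdot M!$, and have the same Legendre symbols modulo the odd prime factors of $d_0$;
    \item each pool lies in some $(x,2x]$ with $x\geq x_0$, and has at least $x/\cL^{10}$ elements.
\end{enumerate}
\end{definition}

\begin{lemma} \label{lem: boxes}
One can attach to each $f$ a collection of disjoint boxes, depending only on $f$ modulo the primes up to $D$, with the following property.
Outside a set of curves of upper density $o(1)$, the boxes cover all but $o(D)$ of the squarefree integers in $[1,D]$.
\end{lemma}
\begin{proof}
Cut $(x_0,\infty)$ into intervals $(x,(1+1/\cL)x]$.
Call a squarefree $d$ typical if it has at most $2\log\cL$ prime factors, no two in the same interval, and at least $r+s$ prime factors larger than $x_0$ of each of the three types.
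For such a $d$, select its $r$ largest active, $r$ largest silent, and $s$ largest mixing prime factors. Let $d_0$ be the product of the others.
Let each selected prime vary in its interval, keeping its type and the data in (2).
The resulting sets partition the typical integers. We keep those that lie in $[1,D]$ and satisfy (3).

Each type occurs for a proportion $\gg_g1$ of the polynomials modulo $p$, independently for different $p$.
By Chebyshev's inequality, outside a set of curves of upper density $o(1)$, the primes of each type in $(x_0,D]$ have reciprocal sum $\gg\log\cL$.
Only $O(D\log\cL/\cL)$ integers have two prime factors in one interval.
So, by the Tur\'an--Kubilius inequality, all but $o(D)$ squarefree $d\leq D$ are typical.

The sets not contained in $[1,D]$ account for $O(D/\cL)$ of these integers.
Suppose that the pool of a selected prime $p$ violates (3).
There are $O(\cL^2)$ choices for its interval $(x,(1+1/\cL)x]$ and at most $D/x$ for $d/p$.
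Given these, there are $O(\cL^2)$ choices for the data in (2), and then fewer than $x/\cL^{10}$ for $p$.
This accounts for $O(D/\cL^6)$ integers.
\end{proof}

From now on we use only these boxes, and $S:=\{\infty\}\cup\{p\leq D\}$.
For a box with least element $d$, let $\Sel^\circ\subset H^1(\bQ,J[2])$ be defined by the conditions $L_p$ at the primes in the pools and $L_v^d$ elsewhere.
If $p^2\nmid\Delta(f)$ for all $p>M$, then Lemma \ref{lem: local} shows that every $d$ in the box gives the same conditions, and that $\Sel^\circ\subset R_S$.

Call $x\in V_S$ \emph{biased} if there are an integer $b\leq D$ and a mixing pool $\mathcal M$, containing no divisor of $b$, such that
\begin{align*}
    x_p\in L_p\ \text{ for all } M<p\leq D \text{ with } p\nmid b,\qquad \Bigl|\sum_{\ell\in\mathcal M}(-1)^{x_\ell}\Bigr|>(\#\mathcal M)^{2/3}.
\end{align*}
Here $x_\ell\in L_\ell\cong\bF_2$.
There are $O(D^2)$ pairs $(b,\mathcal M)$.
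For each of them, at most $D^{O(1)}(\#V_S)^{1/2}$ vectors satisfy the first condition.
By Hoeffding's inequality, a proportion at most $2\exp(-(\#\mathcal M)^{1/3}/2)$ of these satisfy the second.
Hence, uniformly in $f$,
\begin{align} \label{eqn: biased}
    \#\{x\in V_S: x\text{ is biased}\}=o\bigl((\#V_S)^{1/2}\bigr).
\end{align}

\begin{proposition} \label{prop: generic}
Let $\varepsilon>0$, and let $a\bmod m$ be a residue class.
There are $M\geq m$ and $K$ such that, for all $r,s$ and all sufficiently large $D$, the following hold outside a set of curves of upper density at most $\varepsilon$.
\begin{enumerate}
    \item The Galois group of $f$ is $S_n$, and $p^2\nmid\Delta(f)$ for all $p>M$.
    \item No nonzero element of $R_S$ has biased localization.
    \item The boxes with $\#\Sel^\circ\leq K$ cover all but $\varepsilon D$ of the squarefree $d\leq D$.
    \item The sum of $(-1)^{\dim\Sel_2(J^d)}$ over the squarefree $d\equiv a\pmod m$ in $[1,D]$ has absolute value at most $\varepsilon D$.
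\end{enumerate}
\end{proposition}
\begin{proof}
Consider the monic polynomials of degree $n$ whose discriminant is divisible by $p^2$ for some $p>M$.
Their upper density tends to $0$ as $M\to\infty$, by \cite[Theorem 1.5]{BSW22} for large $p$ and by counting residues modulo $p^2$ for small $p$.
The translations $f(x)\mapsto f(x+c)$ transfer this to polynomials with $a_1=0$.
Together with Hilbert's irreducibility theorem, this gives (1).

Part (2) follows from \eqref{eqn: biased} and Proposition \ref{prop: count}.

For (3), fix $d\leq D$.
Let $\cB(f)$ be the product of the Lagrangians defining $\Sel^\circ$ for the box containing $d$, or the empty set if there is no such box.
By Proposition \ref{prop: count} with $\eta=1$, the curves that satisfy (1) and have $\#\Sel^\circ>K$ for this box have upper density $O_g(1/K)$.
Sum over $d$, and apply Markov's inequality and Lemma \ref{lem: boxes}. The resulting $K$ does not depend on $r$ or $s$.

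For (4), let $\omega(f,d)$ be the product of the signs $(-1)^{\dim L_v/(L_v\cap L_v^d)}$ over $v=\infty$, $v\leq M$ and $v\mid d$.
When (1) holds, Theorem \ref{thm: PR} shows that the sum in (4) is $\pm\sum_d\omega(f,d)$.
The mean of $\omega(f,d)\omega(f,d')$ over integral $f$, ordered by height, is a product of local means.
For all but $o(D^2)$ pairs, some prime $p>x_0$ divides $d$ and not $d'$.
If $p\nmid\Delta(f)$, the sign at $p$ is minus the M\"obius function of $f\bmod p$, by Lemma \ref{lem: local}.
The M\"obius function sums to zero over the monic polynomials of degree $n$, and by translation over those with $a_1=0$.
So the local mean at $p$ is $O(1/p)$.
Thus $\sum_d\omega(f,d)$ has mean square $o(D^2)$, which gives (4).
\end{proof}

\section{Lifts of random alternating matrices} \label{sec: lift}

\subsection{Two lemmas}

Let $\Lambda_r$ be the ring of functions $\bF_2^r\to\bZ_2$ spanned over $\bZ_2$ by the characters.
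We regard the coordinates $\xi_i$ as functions with values in $\{0,1\}\subset\bZ_2$, and put $\pi_i:=2\xi_i$.
The products $\pi_I=\prod_{i\in I}\pi_i$ form a basis of $\Lambda_r$.
This ring is local and stable under translations, and $\Lambda_r/2\Lambda_r=\bF_2[\pi_1,\ldots,\pi_r]/(\pi_i^2)$.
The values of any one element are all congruent modulo $2$.
Let $\psi(x)=\exp(2\pi ix)$ be the standard character of $\bQ_2/\bZ_2$.

\begin{lemma} \label{lem: gowers}
For $j\geq1$ and $\varepsilon>0$ there is $\rho$ with the following property.
Let $\theta:\bF_2^h\to\bZ_2$ satisfy $2\theta=\sum_Ic_I\pi_I\in\Lambda_h$.
Let $T(\theta)$ be the symmetric matrix over $\bF_2$ with diagonal entries $c_{\{\alpha\}}$ and off-diagonal entries $c_{\{\alpha,\beta\}}$.
If $T(\theta)$ has nonzero diagonal and rank at least $\rho$, then $|\bE_\xi\,\psi(\theta(\xi)/2^j)|\leq\varepsilon$.
\end{lemma}
\begin{proof}
If $j=1$ the mean is zero, since $\theta\bmod2$ is affine and nonconstant.
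Let $j\geq2$, and write $2\theta(\xi)=\sum_\gamma a_\gamma(-1)^{\gamma\cdot\xi}$.
Define multilinear forms over $\bF_2$ by
\begin{align*}
    T_j(x_1,\ldots,x_j):=\sum_\gamma a_\gamma(\gamma\cdot x_1)\cdots(\gamma\cdot x_j).
\end{align*}
The matrix of $T_2$ is $T(\theta)$, and
\begin{align} \label{eqn: diagonal}
    T_j(x,\ldots,x,x')=T_2(x,x').
\end{align}
The iterated difference of $\theta$ in the directions $x_1,\ldots,x_j$ is $2^{j-1}T_j(x_1,\ldots,x_j)$ modulo $2^j$.
So $j$ applications of the Cauchy--Schwarz inequality give $|\bE\,\psi(\theta/2^j)|^{2^j}\leq\bE(-1)^{T_j}$.

Suppose that the right side exceeds $\varepsilon^{2^j}$.
We use the theorem that partition rank is bounded in terms of analytic rank \cite{Jan, Mil}.
It says that $T_j=\sum_{i\leq c}A_iB_i$ with $c=c(j,\varepsilon)$, where $A_i$ and $B_i$ are multilinear forms in complementary nonempty sets of the variables.
We may assume that $B_i$ involves $x_j$.
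The polynomial $\prod_i(1+A_i(x,\ldots,x))$ has degree at most $cj$ and is nonzero at $x=0$.
So it is nonzero on a proportion at least $2^{-cj}$ of $\bF_2^h$.
By \eqref{eqn: diagonal}, all these points lie in the kernel of $T_2$.
Hence $\rank T(\theta)\leq cj$.
\end{proof}

\begin{lemma} \label{lem: ramsey}
Let $u$ be any $h\times h$ matrix over $\bF_2$.
For $\omega\in\bF_2^h$, let $T_\omega$ have diagonal entries $\omega_\alpha$ and off-diagonal entries $u_{\alpha\beta}\omega_\beta+u_{\beta\alpha}\omega_\alpha$.
For each $\rho$, the proportion of $\omega$ with $\rank T_\omega<\rho$ tends to $0$ as $h\to\infty$, uniformly in $u$.
\end{lemma}
\begin{proof}
For large $h$, Ramsey's theorem gives as many disjoint sets $\{\alpha_1<\cdots<\alpha_{2\rho}\}$ as we wish, on each of which the pair $(u_{\alpha_i\alpha_j},u_{\alpha_j\alpha_i})$ is the same for all $i<j$.
Consider one such set.
If the two entries of the pair are equal, take $\omega=1$ on the set. The corresponding principal submatrix of $T_\omega$ is the identity.
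Otherwise, after reversing the order if necessary, the pair is $(1,0)$.
Take $\omega=0$ at the odd positions and $\omega=1$ at the even ones. The odd rows and even columns then form a unitriangular matrix.
So each set forces $\rank T_\omega\geq\rho$ with probability at least $4^{-\rho}$, and these events are independent.
\end{proof}

\subsection{Equidistribution of Schur complements}

We consider matrices of size $e+2r$, divided into a block of size $e$ with index $0$ and blocks of size $2$ with indices $1,\ldots,r$.
The index $*$ stands for all of $1,\ldots,r$.
Put $\sD(\xi):=\diag(0,\xi_1\Omega,\ldots,\xi_r\Omega)$.

\begin{definition}
A matrix-valued function $\sA$ on $\bF_2^r$ is \emph{admissible} if
\begin{align*}
    \sA=\sA_0+\sD+2(\sN_0+\sD\sN_1+\sN_2\sD)
\end{align*}
for a constant matrix $\sA_0$ over $\bZ_2$ and matrices $\sN_0,\sN_1,\sN_2$ over $\Lambda_r$.
Where $\sA_{**}$ is invertible over $\bZ_2$, we put $\Theta:=\sA_{00}-\sA_{0*}\sA_{**}^{-1}\sA_{*0}$.
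\end{definition}

As $r\to\infty$, the probability that a uniform alternating matrix of size $2r$ over $\bF_2$ is invertible tends to
\begin{align*}
    \kappa:=\prod_{i\geq1}(1-2^{1-2i})=\prod_{i\geq1}(1+2^{-i})^{-1}.
\end{align*}

\begin{proposition} \label{prop: lift}
For $e,k\geq1$ and $\varepsilon>0$ there is $\delta>0$ such that the following holds for $r>1/\delta$.
Let $\sA$ be a random admissible function, and let $\xi\in\bF_2^r$ be uniform and independent of $\sA$.
Suppose that $\sA(\xi)\bmod2$ is within $\delta$ of uniform among the alternating matrices with a prescribed $00$ block.
Let $\Theta_0$ be an alternating $e\times e$ matrix over $\bZ/2^k$.
Then the probability that $\sA_{**}(\xi)$ is invertible and $\Theta(\xi)\equiv\Theta_0$ above the diagonal is within $\varepsilon$ of $\kappa\,2^{-k\binom e2}$.
\end{proposition}

\begin{proof}
Let $1\leq j\leq k$, and let $\lambda(X)=\sum_{a<b}\lambda_{ab}X_{ab}$ have integer coefficients, not all even.
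Put $\Psi(\xi):=\psi(\lambda(\Theta(\xi))/2^j)$ if $\sA_{**}(\xi)$ is invertible, and $\Psi(\xi):=0$ otherwise.
By Fourier inversion, it suffices to show that $\bE\Psi\to0$ as $\delta\to0$.
Choose $a<b$ with $\lambda_{ab}$ odd, and let $c,c'$ be the $a$-th and $b$-th standard row vectors. Then
\begin{align} \label{eqn: lambda}
    \lambda(c^{t}c')\text{ is odd},\qquad \lambda(c^{t}c)=\lambda(c'^{t}c)=\lambda(c'^{t}c')=0.
\end{align}

\emph{Step 1: a normal form.}
Add one more block of size $e$, with index $E$, and put
\begin{align*}
    \sM:=\begin{pmatrix}0&1&0\\1&\sA_{00}&\sA_{0*}\\0&\sA_{*0}&\sA_{**}\end{pmatrix}.
\end{align*}
This matrix is invertible exactly when $\sA_{**}$ is.
The blocks $EE$, $*E$ and $**$ of its inverse are $-\Theta$, $-\sA_{**}^{-1}\sA_{*0}$ and $\sA_{**}^{-1}$.

Call a matrix over $\Lambda_r$ \emph{flat} if it is congruent to a constant matrix modulo $2\Lambda_r$.
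Products and inverses of flat matrices are flat.
Extend $\sD$ and the $\sN_i$ by zero on the new block.
Since $4\sN_2\sD\sN_1$ has entries in $2\Lambda_r$, we have
\begin{align*}
    \sM=(1+2\sN_2)(\sN+\sD)(1+2\sN_1)
\end{align*}
with $\sN$ flat.
The outer factors change neither the $EE$ block of the inverse nor the reduction modulo $2$.

Fix $\sA$ and a point $\xi$ at which $\sM$ is invertible, and put $\overline B:=\sM(\xi)^{-1}\bmod 2$.
As a function of $x\in\bF_2^r$, the matrix $B(x):=(\sN(\xi+x)+\sD(\xi))^{-1}$ is flat with reduction $\overline B$.
Let $\sD'(x):=\sD(\xi+x)-\sD(\xi)$, whose blocks are $\pm x_i\Omega$.
Then $\sM(\xi+x)$ is invertible exactly when $1+B\sD'$ is, and in that case $-\Theta(\xi+x)$ is the $EE$ block of
\begin{align} \label{eqn: woodbury}
    (B^{-1}+\sD')^{-1}=B-B\sD'(1+B\sD')^{-1}B.
\end{align}

\emph{Step 2: a pattern that forces cancellation.}
Take $h+2^h$ of the indices $1,\ldots,r$.
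Label $h$ of them by $\alpha\in I:=\{1,\ldots,h\}$ and the others by $\omega\in\bF_2^h$.
A \emph{pattern} on these indices prescribes the submatrix of $\overline B$ on them and $E$, except for the $EE$ block.
We use the symmetric pattern
\begin{align} \label{eqn: pattern}
    \overline B_{\alpha\beta}=0,\quad \overline B_{\omega\omega'}=0,\quad
    \overline B_{\alpha\omega}=\begin{pmatrix}0&0\\ \omega_\alpha&0\end{pmatrix},\quad
    \overline B_{\alpha E}=\begin{pmatrix}c\\0\end{pmatrix},\quad
    \overline B_{\omega E}=\begin{pmatrix}0\\c'\end{pmatrix},
\end{align}
including the cases $\alpha=\beta$ and $\omega=\omega'$.
Let $X_\omega\cong\bF_2^h$ be the set of $x$ that are arbitrary on $I$, equal to $1$ at the index $\omega$, and zero elsewhere. Let $X_*:=\bigcup_\omega X_\omega$.
We claim that \eqref{eqn: pattern} implies
\begin{align} \label{eqn: cancel}
    |\bE_{x\in X_*}\Psi(\xi+x)|\leq\varepsilon_h,
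\end{align}
where $\varepsilon_h\to0$ as $h\to\infty$, and $\varepsilon_h$ depends only on $h$ and $j$.

Restrict all functions to $X_\omega$.
We apply \eqref{eqn: woodbury} in two stages, first for the block $\omega$ alone.
This replaces $B$ by the flat matrix
\begin{align} \label{eqn: first stage}
    B'=B\mp B_{\bullet\omega}\Omega(1\pm B_{\omega\omega}\Omega)^{-1}B_{\omega\bullet}
\end{align}
over $\Lambda_h$.
By \eqref{eqn: pattern}, modulo $2\Lambda_h$ we have $B'_{\alpha\beta}\equiv0$, $B'_{\alpha E}\equiv b_\alpha$ and $B'_{E\alpha}\equiv b_\alpha^t$, where $b_\alpha$ has rows $c$ and $\omega_\alpha c'$.
Write $B'_{II}=2U$ with $U$ over $\Lambda_h$, and let $\overline U$ be the common value of $U$ modulo $2$.
Put $\Pi:=\diag(\pm\pi_\alpha\Omega)$.
The second stage shows that $\sM(\xi+x)$ is invertible for all $x\in X_\omega$, and that
\begin{align*}
    -2\Theta(\xi+x)=2B'_{EE}-B'_{EI}\Pi(1+U\Pi)^{-1}B'_{IE}.
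\end{align*}
This matrix has entries in $\Lambda_h$.
Modulo $2\Lambda_h$ and monomials of degree at least $3$, it equals
\begin{align*}
    \sum_\alpha\pi_\alpha\,b_\alpha^t\Omega b_\alpha+\sum_{\alpha\neq\beta}\pi_\alpha\pi_\beta\,b_\alpha^t\Omega\overline U_{\alpha\beta}\Omega b_\beta.
\end{align*}
Put $\theta(x):=\lambda(\Theta(\xi+x))$, and let $u^\omega_{\alpha\beta}$ be the lower left entry of $\overline U_{\alpha\beta}$.
By \eqref{eqn: lambda}, the matrix $T(\theta)$ has diagonal entries $\omega_\alpha$ and off-diagonal entries $u^\omega_{\alpha\beta}\omega_\beta+u^\omega_{\beta\alpha}\omega_\alpha$.

The matrix $u^\omega$ is unknown, but it hardly depends on $\omega$.
Indeed, $B_{II}/2$ has entries in $\Lambda_r$, so its value modulo $2$ is the same at all $x\in\bF_2^r$.
Let $u$ consist of the lower left entries of the blocks of this value.
At any point of $X_\omega$, the integral matrix $(B'_{II}-B_{II})/2$ has rank at most $2$ by \eqref{eqn: first stage}, and so does its reduction.
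Hence $\rank(u^\omega-u)\leq2$.
Therefore $\rank T(\theta)\geq\rank T_\omega-4$, where $T_\omega$ is attached to $u$ as in Lemma \ref{lem: ramsey}.
Now \eqref{eqn: cancel} follows from Lemmas \ref{lem: gowers} and \ref{lem: ramsey}.

\emph{Step 3: averaging over the positions of the pattern.}
Fix $h$, and choose $R=\lfloor r/(h+2^h)\rfloor$ disjoint labeled sets of indices.
For $x\in X_*$, let $x^{(l)}$ be the corresponding vector supported on the $l$-th set.
Let $\cG_l$ be the event that $\sM(\xi)$ is invertible and \eqref{eqn: pattern} holds on the $l$-th set.
Let $\cG_l^x$ be the same event for the point $\xi+x^{(l)}$.
By \eqref{eqn: woodbury} modulo $2$, the pattern at either of the points $\xi$ and $\xi+x^{(l)}$ determines the invertibility and the pattern at the other.
So $\cG_l^x$ is the event that $\sM(\xi)$ is invertible and $\overline B$ shows a certain alternating pattern, depending only on $x$, on the $l$-th set.

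Suppose first that $\sA(\xi)\bmod 2$ is exactly uniform, and condition on invertibility.
Then $\overline B_{**}$ is a uniform nondegenerate alternating matrix, and $\overline B_{*E}$ is uniform and independent of it.
A principal submatrix of $\overline B_{**}$ of bounded size is distributed as the Gram matrix of random linearly independent vectors in a symplectic space of dimension $2r$.
So it is asymptotically uniform as $r\to\infty$.
Thus the events $\cG_l^x$ are asymptotically pairwise independent in $l$, with conditional probability tending to a number $\varrho>0$ that depends only on $e$ and $h$.
By Chebyshev's inequality,
\begin{align*}
    \bE\,\Bigl|\frac1{\varrho R}\sum_{l}\mathbf 1_{\cG_l^x}-\mathbf 1_{\sM(\xi)\text{ invertible}}\Bigr|\longrightarrow0\qquad\text{as }\delta\to0.
\end{align*}
This remains true under our hypothesis, which changes the left side by $O(\delta/\varrho)$.

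Multiply by $\Psi(\xi)$, translate the uniform variable $\xi$ by $x^{(l)}$ in the $l$-th term, and average over $x$. We obtain
\begin{align*}
    \bE\Psi=\frac1{\varrho R}\sum_l\bE\Bigl[\mathbf 1_{\cG_l}\,\bE_{x\in X_*}\Psi(\xi+x^{(l)})\Bigr]+o(1).
\end{align*}
By \eqref{eqn: cancel}, $|\bE\Psi|\leq\varepsilon_h+o(1)$.
Since $h$ is arbitrary, the proposition follows.
\end{proof}

\section{Average rank} \label{sec: AR}

\subsection{Selmer groups in a box}

Our aim in this subsection is the following statement about a single curve.

\begin{proposition} \label{prop: box}
Given $k,K,M$ and $\varepsilon>0$, there are $r$ and $s$ such that the following holds for all large $D$.
Let $C$ satisfy (1) and (2) of Proposition \ref{prop: generic}, and consider a box with $\#\Sel^\circ\leq K$.
Then the parity $\iota$ of $\dim\Sel_2(J^d)$ is constant on the box, and the distribution of $\Sel_{2^k}(J^d)$ over the box is within $\varepsilon$ of $\mu_k^\iota$.
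\end{proposition}

By Theorem \ref{thm: PR} and Lemma \ref{lem: local}, we have $\dim\Sel_2(J^d)\equiv\dim\Sel^\circ+s\pmod2$. This proves the first assertion.
For the second, we choose a multiple $e$ of $2g$, then $r$, then $s$, then $D$, each large in terms of the earlier ones.
All estimates are uniform in the curve and the box.

Put $N:=2^{k+1}$ and $\cK:=\bQ(J[2N],\sqrt p:p\leq D)$.
Let $\Sigma$ be a set of $e/2g$ primes larger than $D$ that do not divide $\Delta(f)$ and split completely in $\cK$.
The module
\begin{align*}
    \cV:=\bigoplus_{v\in\Sigma}H^1(\bQ_v,J^d[N])
\end{align*}
is the same for all $d\leq D$, and it is free of rank $2e$ over $\bZ/N$.
Using the Weil pairing, give it the split quadratic form $\sum_v\langle w(F_v),w(\tau_v)\rangle$.
Since $v\equiv1\pmod{2N}$, this form polarizes to the Tate pairing for a suitable choice of the $\tau_v$.
Under $\cV/2\cong\cV[2]=V_\Sigma$ it becomes $\sum_v\fq_v$.
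Indeed, at each $v$ the two forms have the same polarization, and both vanish on $L_v$ and on the complementary Kummer subgroup of a ramified twist.
The unramified submodule $Z\subset\cV$ is Lagrangian.

Let $\Sel_N^\Sigma(J^d)$ be the $N$-Selmer group with no condition at $\Sigma$.
Suppose that it maps injectively onto a direct summand of $\cV$ whose reduction modulo $2^k$ is Lagrangian.
We then call this reduction $W(d)$.
Since $J[2](\bQ)=0$, we have
\begin{align} \label{eqn: intersection}
    \Sel_{2^k}(J^d)=\Sel_N(J^d)[2^k]\cong W(d)\cap(Z/2^k).
\end{align}
We will show that $W(d)$ is usually defined and is nearly uniform in a component.

\begin{lemma} \label{lem: auxiliary}
We can choose $\Sigma$ so that no nonzero $w\in R_{S\cup\Sigma}$ has biased localization in $V_S$.
\end{lemma}
\begin{proof}
Let $R'\subset R_S$ be the kernel of restriction to $\cK$.
The group $\Gal(\cK/\bQ(J[2N]))$ is central in $\Gal(\cK/\bQ)$, and $J[2](\bQ)=0$.
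By inflation and restriction, $R'$ embeds in $H^1(\Gal(\bQ(J[2N])/\bQ),J[2])$. Hence $\#R'=O_{g,k}(1)$.

Choose $\sigma_1,\ldots,\sigma_{e/2g}\in G_{\cK}$ independently for Haar measure, and let $(t_i)\in J[2]^{e/2g}$ be nonzero.
As $J[2]$ is irreducible, every $w'\in R_S\setminus R'$ maps $G_\cK$ onto $J[2]$.
So $w'\mapsto\sum_i\langle t_i,w'(\sigma_i)\rangle$ is a uniform linear functional on $R_S/R'$.
For a given $x\in V_S$, it equals $w'\mapsto\langle x,w'_S\rangle$ with probability at most $\#R'/\#R_S\ll(\#V_S)^{-1/2}$.
By \eqref{eqn: biased}, we can choose the $\sigma_i$ so that this equality holds for no biased $x$ and no nonzero $(t_i)$.

By the Chebotarev density theorem, choose $\Sigma$ with Frobenius elements $\sigma_i$ in the extension of $\cK$ cut out by $R_S$. The size of these primes plays no role.
If $w\in R_{S\cup\Sigma}$ is ramified at $\Sigma$, then reciprocity gives the above equality for $x=w_S$ and $(t_i)=(w(\tau_v))_{v\in\Sigma}$. So $w_S$ is not biased.
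Otherwise $w\in R_S$, and Proposition \ref{prop: generic} (2) applies.
\end{proof}

For $d$ in the box, let $R(d)$ be the $2$-Selmer group of $J^d$ with no condition at $\Sigma':=\Sigma\cup\{p_1,\ldots,p_r\}$.
Its image $\mathbf W(d)\subset V_{\Sigma'}$ is a Lagrangian of dimension $e':=e+2r$.
Neither depends on the silent primes $q_i$.

\begin{lemma} \label{lem: mixing}
Fix $p_1,\ldots,p_r$, and choose the $\ell_j$ uniformly in their pools.
Then $R(d)\to V_{\Sigma'}$ is injective with probability $1-O(4^{-r})$, and $\mathbf W(d)$ is within $O(4^{-r})$ of uniform in a component.
\end{lemma}
\begin{proof}
Let $R_j$ be defined by no condition at $\Sigma'$, the ramified Lagrangian at $\ell_1,\ldots,\ell_j$, and the conditions of $\Sel^\circ$ elsewhere. Thus $R_s=R(d)$.
Let $W_j$ and $Z_j$ be the image and kernel of $R_j\to V_{\Sigma'}$, and put $\zeta_j:=\dim Z_j$.
Then $2^{\zeta_0}\leq K$.

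Localization at $\ell=\ell_{j+1}$ is a functional $\phi:R_j\to L_\ell\cong\bF_2$.
Relaxing the condition at $\ell$ gives a Lagrangian $\widetilde W\subset V_{\Sigma'}\oplus V_\ell$. There are three cases.
\begin{itemize}
    \item If $\phi(Z_j)\neq0$, then $\widetilde W=W_j\oplus L_\ell$. So $W_{j+1}=W_j$ and $\zeta_{j+1}=\zeta_j-1$.
    \item If $\phi=0$, then $\widetilde W=W_j\oplus L_\ell^d$. So $W_{j+1}=W_j$ and $\zeta_{j+1}=\zeta_j+1$.
    \item Otherwise $\widetilde W\cap V_\ell=0$, and $\widetilde W$ surjects onto $V_\ell$. Then $\zeta_{j+1}=\zeta_j$, and $W_{j+1}$ is the other Lagrangian containing the hyperplane $\ker\phi\subset W_j$.
\end{itemize}
Apply Lemma \ref{lem: auxiliary} with $b=d_0p_1\cdots p_r\ell_1\cdots\ell_j$.
It shows that, for each nonzero $w\in R_j$, the mean of $(-1)^{\phi(w)}$ over $\ell\in\mathcal M_{j+1}$ tends to $0$ as $D\to\infty$.
Since $\dim R_j$ is bounded, $\phi$ is asymptotically uniform.

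So $(\zeta_j,W_j)_{j\leq s}$ is asymptotically the following Markov chain.
From $(\zeta,W)$ it moves to $(\zeta-1,W)$ with probability $1-2^{-\zeta}$.
It moves with probability $2^{-\zeta-e'}$ to $(\zeta+1,W)$, and with the same probability to each $(\zeta,W')$ such that $W\cap W'$ is a hyperplane.
This chain is irreducible of period $2$.
It is reversible for weights $c_\zeta$ that are independent of $W$ and satisfy
\begin{align*}
    \frac{c_{\zeta+1}}{c_\zeta}=\frac{2^{-\zeta-e'}}{1-2^{-\zeta-1}}\leq2^{1-e'}.
\end{align*}
In each of the two periodic classes, the states with $\zeta=0$ form one component and carry all but $O(2^{-e'})$ of the weight.
There are finitely many possible initial states, so the lemma follows for large $s$.
\end{proof}

Let $R^0\subset R(d)$ be the subgroup unramified at $p_1,\ldots,p_r$. It depends only on the mixing primes.
A \emph{subbox} is obtained by fixing the mixing primes, and restricting each $P_i$ and $Q_i$ to its primes with given Legendre symbols modulo $\ell_1,\ldots,\ell_s$.
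We keep the notation $P_i,Q_i$ for these smaller pools.
Discarding a proportion $O(1/\cL)$ of the box, we may assume that each retains at least $1/\cL$ of its elements.

\begin{lemma} \label{lem: matrix}
Fix a subbox, and coordinates $(y_0,z_0)$ on $\cV$ in which the form is $y_0\cdot z_0$.
Suppose that $y_0$ is injective on $R^0$.
Then there are matrices $A_{ab}(d)$, for $a,b\in\{0\}\cup P_1\cup\cdots\cup P_r$, each of whose entries is a finite sum
\begin{align} \label{eqn: entry}
    \sum_\sigma c_\sigma\chi_d(\sigma),\qquad c_\sigma\in\bZ_2,\quad\sigma\in G_\bQ,
\end{align}
with the following properties.
For $d$ in the subbox, put
\begin{align*}
    A(d):=(A_{ab}(d))_{a,b\in\{0,p_1,\ldots,p_r\}},\qquad \sA(d):=A(d)-\diag\bigl(0,\xi_{p_1}(d)\Phi_{p_1},\ldots,\xi_{p_r}(d)\Phi_{p_r}\bigr).
\end{align*}
\begin{enumerate}
    \item The graph of $A(d)\bmod2$ is $\mathbf W(d)$.
    \item If $\sA_{**}(d)$ is invertible, then the Schur complement $\Theta(d)$ is alternating modulo $2^k$, and $W(d)$ is defined and is its graph.
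\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\sigma_0\in G_\bQ$ acting as an $n$-cycle on the roots of $f$.
Both $\sigma_0-1$ and $-\sigma_0-1$ are invertible on $J[N]$.
So each class in $H^1(\bQ,J^d[N])$ has a unique representative with $w(\sigma_0)=0$, which we call normalized.
Choose a finite quotient $\Gamma$ of $G_\bQ$ through which the action on $J[N]$, the characters $\chi_d$, and the normalized cocycles of all the groups $\Sel_N^\Sigma(J^d)$ and $R(d)$ factor.
Let $\mathcal C$ be the free $\bZ/N$-module of all functions $\Gamma\to J[N]$.

Let $\mathcal Z\subset\mathcal C$ be the submodule defined by the following conditions.
At $\infty$ and the primes dividing $M!\,d_0\ell_1\cdots\ell_s$, the function restricts to a Kummer cocycle for $J^d$.
At every other prime outside $\Sigma$ and the pools $P_i,Q_i$, it restricts to a coboundary on inertia.
By the construction of the subbox, $\mathcal Z$ does not depend on $d$.
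Put $\partial_dw(\sigma,\sigma'):=w(\sigma\sigma')-w(\sigma)-\chi_d(\sigma)\sigma w(\sigma')$, and define a linear map on $\mathcal C$ by
\begin{align*}
    \mathcal D_d(w):=\bigl(\partial_dw,\ w\bmod\mathcal Z,\ w(\sigma_0),\ (y_b(w))_{b}\bigr),
\end{align*}
where $b$ runs over $\{0\}\cup P_1\cup\cdots\cup P_r$.

A $2$-torsion element of the kernel is a normalized $J[2]$-valued cocycle.
By Lemmas \ref{lem: local} and \ref{lem: active}, and since $V_q=0$ for silent $q$, its class lies in $R^0$. It also has $y_0=0$, so it vanishes.
Thus $\mathcal D_d$ is injective.
Fix $d_*$ in the subbox.
As $\mathcal C$ is an injective $\bZ/N$-module, $\mathcal D_{d_*}$ has a left inverse $\mathcal P$.
The entries of $1-\mathcal P\mathcal D_d$ are linear combinations of the even-valued functions $\chi_d(\sigma)-\chi_{d_*}(\sigma)$.
Hence
\begin{align} \label{eqn: left inverse}
    w=\sum_{i=0}^k(1-\mathcal P\mathcal D_d)^i\,\mathcal P\,\mathcal D_d(w)\qquad\text{for all }w\in\mathcal C.
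\end{align}
If $w\in\mathcal Z$ is a normalized cocycle for $J^d[N]$, then $\mathcal D_d(w)=(0,0,0,(y_b(w))_b)$.
Applying $z_a$ to \eqref{eqn: left inverse} and lifting coefficients to $\bZ_2$, we obtain matrices with entries of the form \eqref{eqn: entry} such that
\begin{align} \label{eqn: z=Ay}
    z_a(w)=\sum_bA_{ab}(d)\,y_b(w)
\end{align}
for all such $w$.

For $w$ in $R(d)$ or $\Sel_N^\Sigma(J^d)$, only $b\in\{0,p_1,\ldots,p_r\}$ contribute.
By \eqref{eqn: left inverse}, these $y_b$ are jointly injective on $R(d)$.
Since $\dim\mathbf W(d)=e+2r$, part (1) follows from \eqref{eqn: z=Ay}.

For $w\in\Sel_N^\Sigma(J^d)$, Lemma \ref{lem: active} and \eqref{eqn: z=Ay} give $\sA_{*0}y_0+\sA_{**}y_*=0$.
If $\sA_{**}$ is invertible, then $y_0$ determines $w$, and $z_0=\Theta y_0$.
By Poitou--Tate duality, the image of $\Sel_N^\Sigma(J^d)$ in $\cV$ is its own annihilator.
So it is the whole graph of $\Theta$, and $\Theta+\Theta^t\equiv0\pmod{2^{k+1}}$.
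This proves (2).
\end{proof}

The coefficients $c_\sigma$ of $A_{ab}$ do not depend on which other active primes divide $d$.
This lets us change the local condition at one active prime while keeping control of the rest of the matrix.

\begin{lemma} \label{lem: cubes}
In the situation of Lemma \ref{lem: matrix}, there is a random map $\xi\mapsto d(\xi)$ from $\bF_2^r$ to the subbox, along which only the silent primes vary, such that $\xi\mapsto\sA(d(\xi))$ is admissible and $\xi_{p_i}(d(\xi))=\xi_i$.
For uniform $\xi$ independent of the map, $d(\xi)$ is within $o(1)$ of uniform on the subbox as $D\to\infty$.
\end{lemma}
\begin{proof}
For coefficients bounded by $1$ and supported on odd integers, \cite[Lemma 2]{FI} gives
\begin{align*}
    \sum_{q\leq x}\sum_{p\leq x'}\alpha_q\beta_p\Bigl(\frac qp\Bigr)\ll xx'\min(x,x')^{-1/6}(\log3xx')^{7/6}.
\end{align*}
So there is $\eta=o(1)$ such that, for every subset $Q'\subset Q_i$,
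\begin{align} \label{eqn: bilinear}
    \bE_{p\in P_i}\Bigl|\sum_{q\in Q'}\Bigl(\frac qp\Bigr)\Bigr|\leq\eta\,\#Q_i.
\end{align}

Write $\chi_q=(-1)^{\gamma_q}$ with $\gamma_q$ valued in $\bF_2$.
Choose $p_1,\ldots,p_r$ uniformly.
We construct pairs $q_i^0,q_i^1\in Q_i$ for $i=1,\ldots,r$ in turn.
At step $i$, the \emph{color} of $q\in Q_i$ consists of the symbols $(q/p_j)$ for $j\neq i$, together with the values
\begin{align} \label{eqn: color}
    \sum_\sigma c_\sigma\,\gamma_q(\sigma)\prod_{j\in I}\bigl(\gamma_{q_j^0}(\sigma)+\gamma_{q_j^1}(\sigma)\bigr)\in\bF_2.
\end{align}
Here $I$ runs over the subsets of $\{1,\ldots,i-1\}$, and $(c_\sigma)$ over the entries of the blocks $A_{ab}$ with $a,b\in\{0\}\cup\{p_j:j\neq i\}$.
There are $O_{e,r}(1)$ colors, and their definition does not involve $p_i$.

Fix a small $\delta>0$.
Choose $q_i^0$ uniformly, and let $Q'$ be its color class.
Abandon the construction if $\#Q'<\delta\#Q_i$ or $|\sum_{q\in Q'}(q/p_i)|>\delta^2\#Q_i$.
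Otherwise choose $q_i^1$ uniformly among the $q\in Q'$ with $(q/p_i)=-(q_i^0/p_i)$.

Each pair is chosen with probability at most $3/(\delta(\#Q_i)^2)$.
So the joint distribution of the choices made before step $i$ is at most $(3/\delta)^r$ times the uniform distribution.
Under the uniform distribution, the coloring is independent of $p_i$.
By \eqref{eqn: bilinear}, we abandon with probability $O_{e,r}(\delta+\eta\delta^{-r-2})$.
Given the earlier steps, each of $q_i^0$ and $q_i^1$ takes any value with probability at most $(1+O(\delta))/\#Q_i$.
Let $\delta\to0$ slowly as $D\to\infty$, and condition on success.
Then
\begin{align*}
    d(\xi):=d_0\,\ell_1\cdots\ell_s\prod_{i=1}^rp_i\,q_i^{\xi_i},
\end{align*}
where the superscript selects a member of the pair, is within $o(1)$ of uniform.

Exchanging $q_i^0$ and $q_i^1$ changes $\xi_{p_i}(d)$ and no other $\xi_{p_j}(d)$.
After relabeling within the pairs, we may therefore assume that $\xi_{p_i}(d(\xi))=\xi_i$.

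An entry \eqref{eqn: entry} restricts to an element of $\Lambda_r$, in which the coefficient of $\pi_I$ is congruent to $\sum_\sigma c_\sigma\prod_{j\in I}(\gamma_{q_j^0}+\gamma_{q_j^1})(\sigma)$ modulo $2$.
Consider an entry in the block of $A(d)$ with indices $i,i'\in\{0,\ldots,r\}$.
If $I$ is nonempty and contains neither $i$ nor $i'$, this coefficient is even, by \eqref{eqn: color} at step $\max I$.
So the entry lies in $\bZ_2+2\Lambda_r+2\xi_i\Lambda_r+2\xi_{i'}\Lambda_r$, where $\xi_0:=0$.
Since $-\Phi_{p_i}\equiv\Omega\pmod2$, the function $\sA(d(\xi))$ is admissible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: box}]
Let $d$ be uniform in the box.
Here $o(1)$ refers to $r\to\infty$ with $e$ fixed, and with $s$ and $D$ large enough.
For a Lagrangian $W_0\subset V_\Sigma$, let $\cE(W_0)$ be the event that $R^0\to V_\Sigma$ is injective with image $W_0$.
A uniform Lagrangian in a component of $V_{\Sigma'}$ contains a given nonzero isotropic vector with probability less than $2^{1-e-2r}$.
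So it meets $\bigoplus_iL_{p_i}$ trivially with probability $1-O(2^{-e})$.
By Lemma \ref{lem: mixing},
\begin{align} \label{eqn: total}
    \sum_{W_0}\Pr(\cE(W_0))=1-O(2^{-e})-o(1).
\end{align}

Let $W\subset\cV/2^k$ be a Lagrangian whose reduction lies in the component of $W_0$. We claim that
\begin{align} \label{eqn: each W}
    \Pr\bigl(\cE(W_0)\text{ and }W(d)=W\bigr)\geq\kappa\,2^{-k\binom e2}\Pr(\cE(W_0))-o(1).
\end{align}
We may assume that $\Pr(\cE(W_0))\geq2^{-r}$.
Lift a common complement of $W_0$ and $W/2$ to a Lagrangian of $\cV$, and choose coordinates in which this lift is $\{y_0=0\}$.
Then $W$ is the graph of an alternating matrix $\Theta_0$.
The event $\cE(W_0)$ is a union of subboxes, and Lemmas \ref{lem: matrix} and \ref{lem: cubes} apply to each one that we have kept.

This event holds exactly when $R(d)$ injects into $V_{\Sigma'}$ and $\mathbf W(d)$ is the graph of an alternating matrix whose $00$ block has graph $W_0$.
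Condition on it.
By Lemmas \ref{lem: mixing} and \ref{lem: matrix} (1), $A(d)\bmod2$ is then within $o(1)$ of uniform among such matrices.
Now choose the subbox at random, and write $d=d(\xi)$ as in Lemma \ref{lem: cubes}.
The matrix $A(d(\xi))\bmod 2$ does not depend on $\xi$.
So $\sA(d(\xi))\equiv A(d(\xi))+\sD(\xi)\pmod 2$ is also within $o(1)$ of uniform.
Proposition \ref{prop: lift} and Lemma \ref{lem: matrix} (2) give \eqref{eqn: each W}.

By \eqref{eqn: component}, the size of a component times $\kappa\,2^{-k\binom e2}$ is $1-O(2^{-e})$.
So \eqref{eqn: total} and \eqref{eqn: each W} show that, up to an error $O(2^{-e})+o(1)$, the Lagrangian $W(d)$ is defined and follows a mixture of the uniform distributions on the two components.
Whenever $W(d)$ is defined, taking $2$-torsion in \eqref{eqn: intersection} shows that it lies in the component $\iota$.
The result follows from \eqref{eqn: intersection} and the definition of $\mu_k^\iota$, on taking $e$ and then $r$ large.
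\end{proof}

\subsection{Proof of Theorem \ref{mainthm: twist}}

Let $\varepsilon'>0$ be small.
Choose $k$ so that $\mu$ gives mass at least $1-\varepsilon'$ to the groups $(\bQ_2/\bZ_2)^\iota\oplus A\oplus A$ with $\iota\leq1$ and $2^{k-1}A=0$.
Choose $M$ and $K$ by Proposition \ref{prop: generic}, and then $r$ and $s$ by Proposition \ref{prop: box}, both with $\varepsilon'$ in place of $\varepsilon$.
Let $D$ be large, and let $C$ satisfy (1)--(4) of Proposition \ref{prop: generic}.

Each box lies in one residue class modulo $m$, and the squarefree integers in the class $a$ have positive density.
By (3), (4) and Proposition \ref{prop: box}, the distribution of $\Sel_{2^k}(J^d)$ over this class is within $O_m(\varepsilon')$ of $\frac12(\mu_k^0+\mu_k^1)$.

Every twist of $C$ has a rational point, so its Cassels--Tate pairing is alternating \cite{PS}.
Hence $\Sel_{2^\infty}(J^d)\cong(\bQ_2/\bZ_2)^c\oplus A\oplus A$ for some $c\geq 0$ and some finite $A$.
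Its $2^k$-torsion is $\Sel_{2^k}(J^d)$, since $J[2](\bQ)=0$.
Among groups of this shape, one with $c\leq1$ and $2^{k-1}A=0$ is determined by its $2^k$-torsion.
So the distribution of $\Sel_{2^\infty}(J^d)$ is within $O_m(\varepsilon')$ of $\mu$. \qed

\subsection{Proof of Theorem \ref{mainthm: rank}}

Let $\cF$ be defined modulo $m$, and recall that $\nu=g(2g+3)\geq5$.
Let $\cH^1$ be the set of curves with $\tw(C)=1$, and let $C^d$ be the curve with coefficients $d^ia_i$.
Then $(C,d)\mapsto C^d$ is a bijection from pairs with $C\in\cH^1$ and $d>0$ squarefree onto $\cH$.
We have $\tw(C^d)=d$ and $H(C^d)=d^{1/2}H(C)$.

For $d\equiv a\pmod m$, the condition $C^d\in\cF$ defines a subset $\cF^a\subset\cH^1$ depending only on $a$.
By an elementary sieve, $\cF^a$ has a density, which is positive if $\cF^a$ is nonempty.
Since $\cF$ is nonempty, this is the case for some class $a$ containing a squarefree integer.
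The number of curves in $\cH(X)$ with $\tw=d$ is $O((X^2/d)^\nu)$.
Thus, for large $D$ and then large $X$,
\begin{align*}
    \#\cF_D(X)\asymp_{\cF}X^{2\nu}D^{1-\nu},
\end{align*}
and the curves with $\tw>TD$ form a proportion $O_\cF(T^{1-\nu})$ of $\cF_D(X)$.

Fix $T$ large and $\delta$ small, independently of $D$.
Cover $[D,TD]$ by consecutive intervals $[x,(1+\delta)x)$.
For $d$ in such an interval, replace the condition $H(C^d)\leq X$ by $H(C)\leq Xx^{-1/2}$.
This changes a proportion $O(\delta)$ of the pairs $(C,d)$.
The pairs now form a bounded number of product sets
\begin{align*}
    \cF^a(Xx^{-1/2})\times\{d\in[x,(1+\delta)x): d\text{ squarefree},\ d\equiv a\!\!\pmod m\}.
\end{align*}
Apply Theorem \ref{mainthm: twist} at both ends of each interval, with $\varepsilon=\delta^2$.
For large $D$ and then large $X$, it shows that the distribution of $\Sel_{2^\infty}(J^d)$ over each nonempty product set is within $O_\cF(\delta)$ of $\mu$.
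This proves (1) for $\cF_D$, with an error $\varepsilon_D$ that tends to $0$ as $D\to\infty$.

Let $\cF_{D,T}$ be the set of $C\in\cF$ for which some $d\in[D,TD]$ satisfies $d^i\mid a_i$ for all $i$.
It is a congruence family contained in $\cF_D$, and it contains all but a proportion $O_\cF(T^{1-\nu})$ of $\cF_D$.
So (1) holds for $\cF_{D,T}$ with error $2\varepsilon_D$, for all large $T$.

By \cite[Theorem 1.1]{BG13} and the remark following it, the average of $\#\Sel_2(J)$ is $3$ in every congruence family.
So the limiting second moment of the corank in such a family is bounded by an absolute constant.
By the Cauchy--Schwarz inequality, the average corank over $\cF_{D,T}(X)$ is $\frac12+O(\varepsilon_D^{1/2})$ for large $X$.
The same inequality, applied in $\cH$, shows that the contribution of $\cF_D\setminus\cF_{D,T}$ tends to $0$ as $T\to\infty$ with $D$ fixed.
This proves (2) for $\cF_D$ and for $\cF':=\cF_{D,T}$.
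Finally, $\rank J(\bQ)$ is at most the corank of $\Sel_{2^\infty}(J)$. \qed

\end{document}
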